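\documentclass[11pt]{amsbook}
\usepackage{amsfonts,amssymb}
\title{Uniform boundedness of preperiodic points for quadratic rational maps
over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P35, 37P45, 37F46}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newtheorem{theorem}[section]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\frontmatter
\begin{abstract}
We study finite orbits in algebraic families of rational maps with two
critical points, a class which contains all quadratic rational maps. We show
that, if a non-isotrivial family is parametrised by a complex curve of
gonality $\gamma$, then any finite orbit defined over the curve has
$O(\gamma\log 2\gamma)$ points, with a constant depending only on the degree
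of the maps. This proves the function field form of the Morton--Silverman
conjecture in degree two, in characteristic zero. The proof follows the motion
of a critical value among the points of the orbit, and controls it by
exchanging each point for the other preimages of its image.
\end{abstract}
\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

\section{The setting}
Morton and Silverman \cite{MS} conjectured that the number of preperiodic
points of a rational map over a number field is bounded in terms of the degree
of the map and the degree of the field. This paper is about the geometric form
of their conjecture. The number field is replaced by a finite extension $K$ of
$\C(t)$, so that a map over $K$ is a family of complex rational maps
parametrised by a curve. Families in which the map does not really vary have
to be excluded. For all others, the conjecture asserts that the number of
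preperiodic points in $\PP^1(K)$ is bounded in terms of the degree of the map
and $[K:\C(t)]$. We shall prove this for quadratic rational maps, and for maps
of any degree with two critical points.

\section{Degrees, heights and gonality}
Throughout, $B$ is a compact Riemann surface of genus $g$, and $K=\C(B)$. For
$u\in\PP^1(K)$, we write $\deg u$ for the degree of $u:B\to\PP^1$, which is
$0$ if $u$ is constant. The \emph{height} of $[u_0:\dots:u_k]\in\PP^k(K)$ is
$$\sum_{v\in B}\max_i(-\ord_v u_i).$$
It is the degree of the corresponding map $B\to\PP^k$. The \emph{gonality}
$\gamma(K)$ is the least degree of a nonconstant element of $K$. Thus
$\gamma(K)\le[K:\C(t)]$ for any copy of $\C(t)$ in $K$.

\section{Bicritical maps}
A map $f\in K(z)$ of degree $d\ge2$ is \emph{bicritical} if it has exactly two
critical points in $\PP^1(\overline K)$. Every quadratic map is bicritical.
When the critical points are $0$ and $\infty$, we have $f(z)=M(z^d)$ for a
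M\"obius transformation $M$. The map is \emph{isotrivial} if it is conjugate
over $\overline K$ to a map with coefficients in $\C$. A point is
\emph{preperiodic} if its forward orbit is finite.

\section{Earlier work}
A single non-isotrivial map has only finitely many preperiodic points in
$\PP^1(K)$. This is due to Benedetto \cite{Be1} for polynomials, and to Baker
\cite{Ba2} in general. For polynomials over global fields, Benedetto
\cite{Be2} gave a bound in terms of the number of places of bad reduction.
Doyle and Poonen \cite{DP} proved the conjecture over function fields for the
maps $z^d+c$, and Looper \cite{Lo} deduced it for polynomials from a
conjectural generalisation of the $abc$ inequality. A recent preprint of Ji
and Xie \cite{JX}, which I cite from memory, treats the maps in any one fixed
one-parameter family, with a bound which depends on the family.

The moduli space of quadratic rational maps is a surface, containing curves of
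arbitrarily large degree. A bound for each curve separately is therefore not
enough, and I know of no earlier bound which is uniform over the whole
surface. Our main results are as follows.

\begin{theorem}\label{main1}
For each $d\ge2$ there is a constant $C(d)$ with the following property. Let
$K$ have gonality $\gamma$, and let $f\in K(z)$ be bicritical of degree $d$
and not isotrivial. Then the forward orbit of any preperiodic point of $f$ in
$\PP^1(K)$ has at most $C(d)\,\gamma\log(2\gamma)$ points.
\end{theorem}

\begin{theorem}\label{main2}
For each $d\ge2$ and $D\ge1$ there is a constant $C(d,D)$ such that, whenever
$[K:\C(t)]\le D$, every non-isotrivial bicritical map of degree $d$ over $K$
has at most $C(d,D)$ preperiodic points in $\PP^1(K)$. In particular, this
holds for all non-isotrivial quadratic rational maps.
\end{theorem}

\section{What this says about parameter space}
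By Theorem \ref{main1}, a curve which carries a non-isotrivial family of
quadratic maps, with a marked point of exact period $n\ge2$, has gonality at
least $cn/\log n$, where $c>0$ is an absolute constant. So for large $n$ there
is no such family over any rational, elliptic or hyperelliptic curve. The same
bound applies simultaneously to all components of the curves of marked period
$n$ points over all the spaces $V_k$ of quadratic maps with a critical point
of period $k$.

\section{The connection with captures}
Two features of Rees's study \cite{R} of captures in $V_3$ have loose
analogues here. The first is her Resident's View, in which a parameter
curve is understood by following a critical value through the complement of a
finite invariant set in the dynamical plane. Centres of hyperbolic components
occur where the critical value meets this set. The second is the use of
exchanges between preimages of a set. In \cite{R}, independent exchanges
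produce $2^r$ descriptions of a single map. Here, independent exchanges
produce up to $d^m$ descriptions of a single configuration of $m$ points. All
of these must move slowly in the hyperbolic metric of the parameter curve, and
together they determine the position of the critical value. This bounds the
number of centres by the hyperbolic area. No theorem of \cite{R} is used.

The other ingredients have precedents. Bounding a degree by a hyperbolic area
is familiar from proofs of finiteness theorems for families of curves
\cite{Mc}. Lemma \ref{collisions} is a form of Baker's inequality \cite{Ba1}
for dynamical Green's functions. The estimate of the critical height in Lemma
\ref{normal} follows the method of \cite{BIJL,In}. Playing an estimate for
points of small height against an inequality of Szpiro type goes back to
Hindry and Silverman \cite{HS}. What I believe to be new is Theorem
\ref{config}, with a constant independent of the number of points, and its
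application to orbits.

\section{Contrast with the general case}
The exchanges come from the rotations which preserve $z^d$. A map with three
or more critical points usually has no such symmetry, and the conjecture for
those maps is not settled here. The proof also says nothing about number
fields or about positive characteristic.

\section{Organisation of the paper}
Chapter \ref{ch2} introduces the exchanges and states Theorem \ref{config},
an inequality for moving configurations which involves no dynamics. Chapter
\ref{ch3} proves it, by reduction to configurations of five points. Chapter
\ref{ch4} shows that the points of a long finite orbit meet one another at few
parameters, and meet a critical point of positive canonical height at many.
Chapter \ref{ch5} puts the map in a suitable form and proves the main
theorems.

\chapter{The view from a finite configuration}\label{ch2}

\section{Separated configurations and exchanges}\label{exch}
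Fix $d\ge2$. Let $\xi_1,\dots,\xi_m$ be meromorphic functions on a Riemann
surface $U$, and write
$$\zeta_i=\xi_i^d .$$
We call the configuration \emph{separated} on $U$ if, for every $t\in U$, the
points $\zeta_1(t),\dots,\zeta_m(t)$ of $\PP^1$ are distinct. The $\xi_i$ are
allowed to have zeros and poles. At these, a point of the configuration passes
through a critical point of $z^d$.

An \emph{exchange} replaces each $\xi_i$ by $\epsilon_i\xi_i$, where the
$\epsilon_i$ are $d$'th roots of unity, chosen independently. It does not
change the $\zeta_i$. An \emph{exchanged cross-ratio} is the cross-ratio of
four functions $\epsilon_i\xi_i$ with distinct indices $i$. If the
configuration is separated, then every exchanged cross-ratio omits $0$, $1$
and $\infty$ on $U$. So does every cross-ratio of four of the $\zeta_i$.

\section{The height of a configuration}
By a \emph{product} we mean a function
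$$(\zeta_i-\zeta_j)(\zeta_k-\zeta_l),\qquad i,j,k,l\ \text{distinct}.$$
If the $\xi_i$ are in $K$ and the $\zeta_i$ are distinct, we let
$E(\xi_1,\dots,\xi_m)$ be the height of the projective point whose coordinates
are all the products. Roughly speaking, $E$ counts the parameters at which
some $\zeta_i$ passes through the critical value $\infty$. The next theorem is
proved in Chapter \ref{ch3}.

\begin{theorem}\label{config}
There is a constant $C_1$, depending only on $d$, such that the following
holds for every $m\ge5$. Let $S\subset B$ be finite with $2g-2+\#S>0$, and let
$\xi_1,\dots,\xi_m\in K$ be separated on $B\setminus S$. Then
$$E(\xi_1,\dots,\xi_m)\le C_1\,(2g-2+\#S).$$
\end{theorem}

\section{Remark}
The exchanges are essential, for the statement is false when $d=1$. The
functions $1/(t-i)$, for $1\le i\le m$, take distinct values at every
$t\in\C$, but the products formed from them have height $m-4$.

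\chapter{Quintuples}\label{ch3}

In this chapter $\mathbb D$ is the unit disc. We use Montel's theorem in the
following form: the holomorphic maps
$\mathbb D\to\PP^1\setminus\{0,1,\infty\}$ are equicontinuous at $0$ in the
spherical metric.

\section{The basic lemma}
For a separated quintuple, define
$$A=\frac{\zeta_5-\zeta_3}{\zeta_4-\zeta_3},\qquad
A'=\frac{\zeta_5-\zeta_1}{\zeta_2-\zeta_1},\qquad
Q=\frac{(\zeta_1-\zeta_3)(\zeta_2-\zeta_4)}
{(\zeta_1-\zeta_2)(\zeta_3-\zeta_4)}.$$
Interchanging $(1,2)$ with $(3,4)$ interchanges $A$ with $A'$ and fixes $Q$.
The function $Q$ is a cross-ratio of four of the $\zeta_i$. The functions $A$
and $A'$ are cross-ratios involving the critical value $\infty$, and Montel's
theorem does not apply to them.

\begin{lemma}\label{five}
There is $r=r(d)\in(0,1)$ with the following property. Let
$\xi_1,\dots,\xi_5$ be separated on $\mathbb D$, with $|A|$, $|A'|$ and $|Q|$
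all $\le1$ at $0$. Then $|A|$, $|A'|$ and $|Q|$ are all $\le2$ on
$\{|t|<r\}$.
\end{lemma}

\begin{proof}
For $Q$, this is Montel's theorem. Suppose that it fails for $A$ or $A'$.
Then there are a sequence of quintuples, indexed by $\nu$, and points
$t_\nu\to0$, such that $|A|\le2$ and $|A'|\le2$ on the segment $[0,t_\nu]$,
with equality in one of these at $t_\nu$. By symmetry, and passing to a
subsequence, we can assume that $|A(t_\nu)|=2$.

Pass to a further subsequence, so that $Q$ and each of the finitely many
exchanged cross-ratios converge at $0$. By Montel's theorem, they have the
same limits along any sequence $s_\nu\to0$. We call these limits the
\emph{data}. The limit of $Q$ has modulus $\le1$. We can also assume that the
sets $A([0,t_\nu])$ converge in the Hausdorff metric. The limit is connected,
so it contains infinitely many points $\alpha$ with $1<|\alpha|<2$. We obtain
a contradiction by showing that the data leave only finitely many
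possibilities for such an $\alpha$.

Fix $\alpha$. Choose $s_\nu\in[0,t_\nu]$, not a pole of any $\xi_i$, such that
$A(s_\nu)\to\alpha$. From now on, all functions are evaluated at $s_\nu$, and
we pass to subsequences freely. Multiplying all the $\xi_i$ by a common
positive number changes none of the ratios, so we can assume that
$|\zeta_4-\zeta_3|=1$. Since $\alpha\ne0,1,\infty$, the distances between
$\zeta_3$, $\zeta_4$ and $\zeta_5$ are bounded above and bounded away from
$0$.

\medskip
\noindent\emph{Case 1: $\zeta_3\to\infty$.} After an exchange, we have
$\xi_4/\xi_3\to1$ and $\xi_5/\xi_3\to1$, while $\xi_1/\xi_3$ stays away from
$1$. Then
$$A=\frac{\xi_5-\xi_3}{\xi_4-\xi_3}\,(1+o(1)),\qquad
\frac{\xi_4-\xi_1}{\xi_5-\xi_1}\to1 .$$
So $\alpha$ is the limit of the exchanged cross-ratio
$$\frac{(\xi_5-\xi_3)(\xi_4-\xi_1)}{(\xi_4-\xi_3)(\xi_5-\xi_1)},$$
and is itself one of the data.

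\medskip
\noindent\emph{Case 2: $\zeta_3$ is bounded.} We can assume that
$\xi_i\to z_i\in\PP^1$ for each $i$. The points $z_3$, $z_4$, $z_5$ are finite
and have distinct $d$'th powers, and
\begin{equation}\label{alpha}
\alpha=\frac{z_5^d-z_3^d}{z_4^d-z_3^d}.
\end{equation}
We claim that $z_1$ and $z_2$ are not both $0$. If they are, then
$\zeta_1-\zeta_2\to0$, and $|A'|\le2$ gives $z_5=0$. Then $z_3$ and $z_4$ are
nonzero, and so $Q\to\infty$, which is false. So let $w$ be one of $z_1$,
$z_2$ with $w\ne0$. It is possible that $w=\infty$.

Write $\omega=e^{2\pi i/d}$. If the four points in an exchanged cross-ratio
have distinct limits, then the cross-ratio of the limits is one of the data.
We now rename $z_3$, $z_4$, $z_5$ as $a$, $b$, $c$, with $a\ne0$ and $b\ne0$,
in such a way that the data determine
\begin{equation}\label{fivepts}
(a,\ \omega a,\ b,\ \omega b,\ c)
\end{equation}
up to a M\"obius transformation. There are two possibilities.
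\begin{itemize}
\item Suppose that $w^d$ is not one of $z_3^d$, $z_4^d$, $z_5^d$. Let $a$ and
$b$ be any two nonzero points among the three. The data include the
cross-ratios of
$$(w,c,a,b),\qquad (w,c,a,\omega b),\qquad (w,c,\omega a,b).$$
In the coordinate which sends $w$, $c$, $a$ to $\infty$, $0$, $1$, these
determine $b$, $\omega b$ and $\omega a$ in turn.
\item Suppose that $w^d$ is one of them. Name the points so that $w^d=b^d$ and
$a\ne0$. Then $b\ne0$, because $w\ne0$. After an exchange, $w=\omega b$. So
the data include the cross-ratios of
$$(\omega b,b,c,a),\qquad(\omega b,b,c,\omega a),$$
and these determine \eqref{fivepts}.
\end{itemize}
Only finitely many choices are involved in the naming and the exchanges. With
$u=b/a$, the cross-ratio of $(a,\omega a,b,\omega b)$ is
$$\frac{\omega(1-u)^2}{(1-\omega u)(\omega-u)},$$
which is a nonconstant function of $u$. So there are finitely many
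possibilities for $b/a$. Given $b/a$, the cross-ratio of $(a,\omega a,b,c)$
determines $c/a$. By \eqref{alpha}, there are finitely many possibilities for
$\alpha$.
\end{proof}

\section{From five points to any number}

\begin{lemma}\label{many}
Let $m\ge5$, and let $\xi_1,\dots,\xi_m$ be separated on $\mathbb D$ and
finite at $0$. Let $\Pi_0$ be a product of greatest modulus at $0$. Then
$|\Pi/\Pi_0|\le48$ on $\{|t|<r\}$ for every product $\Pi$, where $r$ is as in
Lemma \ref{five}.
\end{lemma}

\begin{proof}
Number the points so that $\Pi_0=(\zeta_1-\zeta_2)(\zeta_3-\zeta_4)$, and take
any $i\ge5$. For the quintuple $(\xi_1,\dots,\xi_4,\xi_i)$, each of $A$, $A'$
and $Q$ is a product divided by $\Pi_0$. So Lemma \ref{five} applies.

Fix $t$ with $|t|<r$. By continuity, we can assume that $t$ is not a pole of
any $\xi_i$. Write $p=|\zeta_1-\zeta_2|$ and $q=|\zeta_3-\zeta_4|$. We have
$$|\zeta_i-\zeta_1|\le2p,\quad|\zeta_i-\zeta_3|\le2q\quad(i\ge5),\qquad
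|\zeta_1-\zeta_3|\,|\zeta_2-\zeta_4|\le2pq .$$
By symmetry, we can assume that $q\le p$. Then all the $\zeta_i$ with $i\ge3$
are within $2q$ of $\zeta_3$. Using $\zeta_5$, we see that
$|\zeta_1-\zeta_3|\le4p$. So all the points are within $6p$ of $\zeta_1$.

If one factor of $\Pi$ involves neither $\zeta_1$ nor $\zeta_2$, then
$|\Pi|\le4q\cdot12p$. Otherwise
$\Pi=\pm(\zeta_1-\zeta_i)(\zeta_2-\zeta_j)$ with $i,j\ge3$, and
$$|\Pi|\le(|\zeta_1-\zeta_3|+2q)(|\zeta_2-\zeta_4|+3q)
\le(2+12+24+6)\,pq .$$
In both cases $|\Pi|\le48pq$.
\end{proof}

\section{Proof of Theorem \ref{config}}
Near any $v\in B$, let $\Pi_v$ be a product of least order at $v$. The
function $\log\max_\Pi|\Pi/\Pi_v|$ is continuous and subharmonic near $v$. The
Riesz measures of these functions, normalised so that $\log|t|$ has mass $1$,
agree on overlaps. They define a positive measure $\sigma$ on $B$. It has no
atoms, because its local potentials are bounded. It is the curvature of the
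maximum norm on the pull-back of $\mathcal O(1)$ under the map defined by the
products. Hence
$$\sigma(B\setminus S)=\sigma(B)=E .$$

Lift $\sigma$ and the $\xi_i$ to the universal cover $\mathbb D$ of
$B\setminus S$, and call the lifted measure $\tilde\sigma$. Suppose that no
$\xi_i$ has a pole at $0$. By Lemma \ref{many}, the function
$\log\max_\Pi|\Pi/\Pi_0|$ is a potential for $\tilde\sigma$ on $\{|t|<r\}$,
and takes values in $[0,\log48]$ there. Jensen's formula gives
$$\tilde\sigma(\{|t|<r/2\})\le\frac{\log48}{\log2}<6 .$$
Any point of $\mathbb D$ can be moved to $0$ by an automorphism. So, for all
$y$ outside a discrete set, we have $\tilde\sigma(\Delta_y)<6$, where
$\Delta_y$ is the hyperbolic disc with centre $y$ which is congruent to
$\{|t|<r/2\}$. Let $V$ be the hyperbolic area of $\Delta_y$, which depends
only on $d$. Integrate over $y$ in a fundamental domain, with respect to
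hyperbolic area. Since $t\in\Delta_y$ if and only if $y\in\Delta_t$, unfolding
the integral gives
$$V\,\sigma(B\setminus S)=\int\tilde\sigma(\Delta_y)\,dy
\le6\cdot2\pi\,(2g-2+\#S).$$
This proves the theorem, with $C_1=12\pi/V$. \qed

\chapter{Collisions and centres}\label{ch4}

\section{Heights}\label{heights}
In this chapter
$$f(z)=\frac{az^d+b}{cz^d+e}\in K(z),$$
and $h$ is the height of $[a:b:c:e]$. We assume that $h>0$, so that $h\ge1$.
For $v\in B$, scale the coefficients so that their least order at $v$ is $0$,
and let $r_v=\ord_v(ae-bc)$. Then
$$\sum_v r_v=2h .$$
We call $v$ \emph{good} if $r_v=0$, and \emph{bad} otherwise. At a good point,
$f$ specialises to a map of degree $d$. There are at most $2h$ bad points.

A M\"obius transformation of height $h$ increases degrees by at most $h$, and
its inverse has the same height. So $|\deg f(x)-d\deg x|\le h$. Hence the
canonical height $\hat h(x)=\lim_k d^{-k}\deg f^k(x)$ exists, and
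\begin{equation}\label{canon}
\hat h(f(x))=d\,\hat h(x),\qquad|\hat h(x)-\deg x|\le h .
\end{equation}
In particular, $\deg x\le h$ if $x$ is preperiodic.

We assume that $\hat h(\infty)\ge\varepsilon h$ for some $\varepsilon>0$. We
fix a preperiodic point $x_0\in\PP^1(K)$ whose forward orbit has exactly
$n\ge10$ points, and write
$$x_i=f^i(x_0),\qquad m=\lfloor n/2\rfloor,\qquad N=\lceil\log_d n\rceil .$$
Thus $x_0,\dots,x_{n-1}$ are distinct. None of them is $\infty$, because
$\infty$ is not preperiodic.

\section{A surface}
We regard each $y\in\PP^1(K)$ as a section of $B\times\PP^1\to B$. Its
self-intersection is $2\deg y\ge0$. Blow up points of indeterminacy of
$(t,z)\mapsto f_t^N(z)$ until this becomes a morphism $X\to\PP^1$. No blow-up
takes place over a good point. We use the same letter for a section and for
its strict transform. Let $F$ be the class of a fibre of $X\to B$, and let $L$
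be the pull-back of a point under $X\to\PP^1$. Then
\begin{equation}\label{L}
L^2=0,\qquad L\cdot F=d^N,\qquad L\cdot y=\deg f^N(y).
\end{equation}
We shall use the Hodge index theorem in the following form: if $D$ is a real
divisor on $X$, or on a blow-up of $X$, with $D\cdot F=0$, then $D^2\le0$.

\begin{lemma}\label{self}
Every section $y$ satisfies $y^2\ge-(2N+2)h$ on $X$.
\end{lemma}

\begin{proof}
Let $t$ be a local parameter at a bad point $v$. Write $y=[Y(t)]$, where $Y$
is a holomorphic vector with $Y(0)\ne0$. Suppose that $j$ blow-ups over $v$
have had their centres on $y$. Then there are coordinates $(t,w)$ around the
point of $y$ over $v$ in which the map to $\PP^1$ given by the coordinate $z$
is $[Y+t^jW]$, with $W$ holomorphic in $(t,w)$.

Let $\tilde f$ be the homogeneous lift of $f$, with coefficients scaled as in
\ref{heights}. It is the composition of $(Y',Y'')\mapsto(Y'^d,Y''^d)$ with a
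matrix whose determinant has order $r_v$. So $\tilde f(Y)=t^kY_1$, where
$Y_1(0)\ne0$ and $0\le k\le r_v$. If $j>r_v$, then
$$\tilde f(Y+t^jW)=t^k(Y_1+t^{j-k}W_1)$$
with $W_1$ holomorphic. Repeating this $N$ times, we see that $f^N$ is
holomorphic at the point in question as soon as $j>Nr_v$. So at most
$Nr_v+1\le(N+1)r_v$ of the centres over $v$ lie on $y$. Each of them lowers
$y^2$ by $1$, and $\sum_v r_v=2h$.
\end{proof}

\section{There are few collisions}

\begin{lemma}\label{collisions}
The configuration $x_0,\dots,x_{m-1}$ is separated outside a set of at most
$(2N+6)h$ points of $B$.
\end{lemma}

\begin{proof}
The divisor $D=\sum_{i<n}x_i-nd^{-N}L$ has $D\cdot F=0$. We have
$nd^{-N}\le1$ and $L\cdot x_i\le h$. So $D^2\le0$, together with \eqref{L} and
Lemma \ref{self}, gives
\begin{equation}\label{pairs}
\sum_{i\ne j}x_i\cdot x_j\le n(2N+2)h+2nh=n(2N+4)h ,
\end{equation}
where the sum is over ordered pairs of indices less than $n$.

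Suppose that $v$ is good, and that $x_i(v)^d=x_j(v)^d$ for some $i<j<m$. Then
$x_{i+k}(v)=x_{j+k}(v)$ for $1\le k\le n-m$. All these indices are less than
$n$, so we have $n-m\ge n/2$ different pairs of distinct sections meeting over
$v$. Thus $v$ contributes at least $n$ to the left side of \eqref{pairs}. All
contributions are nonnegative, so there are at most $(2N+4)h$ such $v$. There
are at most $2h$ bad points.
\end{proof}

\section{There are many centres}
For $u\in K$, let $p_v(u)=\max(0,-\ord_v u)$ be the order of the pole of $u$
at $v$. Define
$$R=\sum_{v\in B}\ \max_{i<m}\,p_v(x_i).$$
This counts the parameters at which the first half of the orbit meets the
critical point $\infty$. If $x_0$ is periodic, then the good ones among them
are parameters at which this critical point is periodic.

\begin{lemma}\label{centres}
If $m\ge4(2N+5)/\varepsilon$, then
$$R\ge\left(\frac{\varepsilon^2m}{4(2N+5)}-(2N+2)\right)h .$$
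\end{lemma}

\begin{proof}
Starting from $X$, blow up points at which the section $\infty$ meets one of
$x_0,\dots,x_{m-1}$, until there are none left. Each blow-up lowers by $1$ the
intersection number of $\infty$ with every $x_i$ through its centre. So there
are at most $R$ blow-ups in all, and at most $\deg x_i\le h$ of them are
centred on $x_i$. On the new surface, \eqref{L} still holds, and for $i<m$,
$$x_i\cdot\infty=0,\qquad x_i^2\ge-(2N+3)h,\qquad
\infty^2\ge-(2N+2)h-R .$$
For $0<s\le m/2$, let
$$D=\sum_{i<m}x_i-s\,\infty-(m-s)d^{-N}L ,$$
so that $D\cdot F=0$. We have $2(m-s)d^{-N}\le1$ and $L\cdot x_i\le h$. By
\eqref{canon}, $L\cdot\infty\ge d^N\varepsilon h-h$. Discarding the terms
$x_i\cdot x_j\ge0$ with $i\ne j$, we obtain
$$0\ge D^2\ge-m(2N+3)h-s^2\bigl((2N+2)h+R\bigr)-mh+2(m-s)s\varepsilon h-sh .$$
Since $2(m-s)\ge m\ge s$, it follows that
$$s^2\bigl((2N+2)h+R\bigr)\ge m\bigl(s\varepsilon-(2N+5)\bigr)h .$$
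Now take $s=2(2N+5)/\varepsilon$, which is at most $m/2$ by hypothesis.
\end{proof}

\begin{lemma}\label{ER}
$E(x_0,\dots,x_{m-1})\ge d\,(R-6h)$.
\end{lemma}

\begin{proof}
Write $\zeta_i=x_i^d$. These are distinct for $i<m$, because the points
$x_{i+1}$ are, and $\deg\zeta_i\le dh$. Use only the products
$(\zeta_i-\zeta_0)(\zeta_1-\zeta_2)$ for $3\le i<m$. Since
$\sum_v\ord_v(\zeta_1-\zeta_2)=0$, we get
$$E\ge\sum_v\ \max_{3\le i<m}\bigl(-\ord_v(\zeta_i-\zeta_0)\bigr).$$
Let $P_v=\max_{3\le i<m}p_v(\zeta_i)$. If $P_v>p_v(\zeta_0)$, then the term
for $v$ is at least $P_v$. Otherwise, it is at least
$-\ord_v(\zeta_3-\zeta_0)$. In both cases it is at least
$$P_v-p_v(\zeta_0)-\max\bigl(0,\ord_v(\zeta_3-\zeta_0)\bigr).$$
Summing over $v$ gives $E\ge\sum_vP_v-3dh$. Finally,
$\sum_vP_v\ge d(R-3h)$, because the three omitted functions $x_0$, $x_1$,
$x_2$ each have degree at most $h$.
\end{proof}

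\chapter{The main theorems}\label{ch5}

\section{Reductions}
To apply Chapter \ref{ch4}, we need a critical point whose canonical height is
comparable to $h$. To apply Theorem \ref{config}, we need to bound the genus.
The next lemma provides both.

\begin{lemma}\label{normal}
Let $K$, $\gamma$ and $f$ be as in Theorem \ref{main1}, and let
$x_0\in\PP^1(K)$ be preperiodic. After a conjugation over $\overline K$, both
$f$ and $x_0$ are defined over the function field $K_0$ of a curve of genus
$g_0$, the map $f$ has the form in \ref{heights}, and, with heights computed
in $K_0$,
$$h>0,\qquad\hat h(\infty)\ge\frac{h}{2d^{15}},\qquad
g_0\le6\,(d+1)!\,\gamma h .$$
\end{lemma}

\begin{proof}
\emph{The normal form.} Adjoin the critical points and fixed points of $f$ to
$K$. This gives a field $K'$ with $[K':K]\le2(d+1)!$, in which we compute
degrees for the present. Put the critical points at $0$ and $\infty$, so that
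$f(z)=(az^d+b)/(cz^d+e)$. Let $\lambda_0,\dots,\lambda_d$ be the multipliers
of the fixed points, listed with multiplicity. With $J=ae-bc$ and $T=bc/J$, we
have Milnor's formula \cite{Mi}
\begin{equation}\label{prodmult}
\lambda_0\cdots\lambda_d=d^{d+1}T^{d-1}.
\end{equation}
To check this, note that both sides vanish if $bc=0$. Otherwise, the fixed
points are the roots of $cz^{d+1}-az^d+ez-b$, and the multiplier at a root $z$
is $dz^{d-1}(a-cz)^2/J$. The product of the roots is $(-1)^db/c$, and the
product of the numbers $a-cz$ is $c^{d-1}J$. This gives \eqref{prodmult}.

Let $\delta=\max_i\deg\lambda_i$. At most two of the $d+1$ multipliers are
zero, so there is a fixed point whose multiplier is nonzero and has degree
$\delta$. This point is not critical, and we scale $z$ so that it is $1$. Then
$$f(z)=1+\frac{\mu\,(z^d-1)}{1+\beta\,(z^d-1)},$$
where $d\mu$ is the multiplier and $\beta\in K'$. The coefficients of $f$ are
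$\beta+\mu$, $1-\beta-\mu$, $\beta$ and $1-\beta$. So $h$ is the height of
$[1:\mu:\beta]$, and
$$\beta^2-(1-\mu)\beta+\mu T=0 .$$
This equation gives $p_v(\beta)\le p_v(\mu)+p_v(T)$ for every $v$. By
\eqref{prodmult}, $\deg T\le3\delta$. So $\deg\beta\le4\delta$, and
$h\le5\delta$. Also $h>0$, because $f$ is not isotrivial.

\medskip
\emph{The critical height.} Let $v$ be a zero of $\mu$. Write
$|u|=\exp(-\ord_v u)$ and $\kappa=\max(1,|\beta|)$. If $0<|z-1|<1/\kappa$,
then $|z^d-1|=|z-1|$, and so
$$|f(z)-1|=|\mu|\,|z-1| .$$
The critical values are given by $f(\infty)-1=\mu/\beta$ and
$f(0)-1=-\mu/(1-\beta)$. Since $\max(|\beta|,|1-\beta|)=\kappa$, one of the
two critical points, say $c_v$, satisfies $|f(c_v)-1|=|\mu|/\kappa$. Hence,
for every $k\ge1$,
$$0<|f^k(c_v)-1|\le|\mu|^k .$$
Counting the zeros of $f^k(0)-1$ and $f^k(\infty)-1$ at all such $v$, we
obtain
$$\deg f^k(0)+\deg f^k(\infty)\ge k\delta\ge kh/5 .$$
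Take $k=15$. By \eqref{canon},
$$d^{15}\bigl(\hat h(0)+\hat h(\infty)\bigr)\ge3h-2h=h .$$
Conjugation by $1/z$ only permutes the coefficients of $f$. So we can assume
that $\hat h(\infty)\ge h/(2d^{15})$. In particular $x_0\ne\infty$.

\medskip
\emph{The genus.} Let $K_0=\C(\mu,\beta,x_0)\subset K'$. Passing from $K'$ to
$K_0$ divides all degrees and heights by $[K':K_0]$. So the inequality just
proved remains true, and from now on we compute in $K_0$. Gonality does not
increase on passing to a subfield \cite[Proposition A.1]{P}. So $K_0$ contains
a nonconstant $s$ with
$$\deg s\le\gamma(K')\le2(d+1)!\,\gamma .$$
By the primitive element theorem, $K_0=\C(s,u)$ for some $\C$-linear
combination $u$ of $\mu$, $\beta$ and $x_0$. Each of these three has degree at
most $h$, so $\deg u\le3h$. If $u$ is constant, then $g_0=0$. Otherwise,
Riemann's inequality \cite[Corollary 3.11.4]{St} gives
$$g_0\le(\deg s-1)(\deg u-1)\le6\,(d+1)!\,\gamma h .\qedhere$$
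\end{proof}

\section{Proof of Theorem \ref{main1}}
Let the forward orbit of $x_0$ have $n$ points. We work over the field $K_0$
of Lemma \ref{normal}, and use the notation of Chapter \ref{ch4}, with
$\varepsilon=1/(2d^{15})$. We can assume that $n$ is so large, in terms of
$d$, that $n\ge10$ and the hypothesis of Lemma \ref{centres} holds.

Let $S$ be the exceptional set of Lemma \ref{collisions}, with three more
points added so that $2g_0-2+\#S>0$. Since $h\ge1$, we have
$\#S\le(2N+9)h$. Lemma \ref{ER}, Theorem \ref{config} and Lemma \ref{normal}
give
$$d\,(R-6h)\le E(x_0,\dots,x_{m-1})
\le C_1\bigl(12\,(d+1)!\,\gamma+2N+9\bigr)h .$$
Now insert the lower bound for $R$ from Lemma \ref{centres}. Every term is a
multiple of $h$, which therefore cancels. We are left with
$$n\le C_2\,N(\gamma+N),$$
where $C_2$ depends only on $d$, and $N\le1+\log_2n$.

If $\gamma\le N$, then $n\le2C_2(1+\log_2n)^2$, which bounds $n$ in terms of
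$d$. If $\gamma>N$, then $n/(1+\log_2n)\le2C_2\gamma$. In both cases
$n\le C(d)\,\gamma\log(2\gamma)$ for a suitable $C(d)$. \qed

\section{Proof of Theorem \ref{main2}}
We have $\gamma(K)\le D$. Let $n_0=\lfloor C(d)D\log(2D)\rfloor$. By Theorem
\ref{main1}, every preperiodic point in $\PP^1(K)$ satisfies one of the
equations
$$f^i(z)=f^j(z),\qquad0\le i<j\le n_0 .$$
Each of these has at most $d^i+d^j$ solutions in $\PP^1(\overline K)$. So
there are at most $(n_0+1)^2d^{n_0}$ preperiodic points in $\PP^1(K)$. \qed

\end{document}
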